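# Integrality and non-integrality of Ginzburg–Landau limit varifolds on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Canevari, Dipasquale and Orlandi proved that, in the London limit, the energy of critical points of the abelian Yang–Mills–Higgs functional concentrates on a stationary rectifiable varifold of codimension two. They asked whether this varifold is integral. We prove that its density $\theta$ and the density $p$ of the potential energy satisfy the sharp inequality $p\le\lfloor\theta\rfloor$. We deduce that min-max constructions produce integral varifolds, in every dimension, along most values of the parameter. This is new also without magnetic field, where the question was raised by Stern. For general critical points integrality fails: the possible densities are exactly $\{1\}\cup[2,\infty)$, and all of them occur on the round sphere.

## 1. Introduction

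Let $(M,g)$ be a closed connected oriented Riemannian manifold of dimension $n\ge3$, and put $m=n-2$. Fix a Hermitian line bundle over $M$ with a metric connection $D_0$. For a section $u\in W^{1,2}\cap L^\infty$ and a real 1-form $A\in W^{1,2}$, let $D=D_0-iA$, let $F$ be its real curvature form, and set
$$G_\varepsilon(u,A)=\int_M e,\qquad e=\tfrac12|Du|^2+\tfrac12|F|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}.$$
We also treat the *non-magnetic* functional, where the bundle is trivial, $D=d$, and only $u$ varies. All three theorems below hold for both functionals. Write
$$L=|\log\varepsilon|,\quad j=\langle Du,iu\rangle,\quad w=\frac{(1-|u|^2)^2}{2\varepsilon^2},\quad \mu_\varepsilon=\frac{e}{\pi L}\,\mathrm{vol},\quad \nu_\varepsilon=\frac w\pi\,\mathrm{vol}.$$
Note that $\partial G_\varepsilon/\partial L=\int_M w$.

### Previous results

For critical points with $G_\varepsilon=O(L)$, a subsequence satisfies
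$$\mu_\varepsilon\rightharpoonup\mu=\theta\,\mathcal H^m\llcorner\Sigma+f\,\mathrm{vol},\qquad \frac1{2\pi}(dj+F)\rightharpoonup J_*.\tag{1.1}$$
Here $\Sigma$ is closed, $\theta>0$, the measure $\theta\mathcal H^m\llcorner\Sigma$ is the weight of a stationary rectifiable varifold, $f\ge0$ is smooth, and $J_*$ is dual to an integral cycle.

* In the magnetic case this is the main theorem of Canevari–Dipasquale–Orlandi [CDO], and $f=0$. They leave integrality open. It is known for minimizers [CDO1].
* In the non-magnetic case (1.1) goes back to Bethuel–Brezis–Orlandi [BBO]; see [St] and [PS, Theorem 1.1]. Integrality holds for minimizers [LR]. Pigati and Stern [PS] proved that $\theta\in\{1\}\cup[2,\infty)$ almost everywhere. They realized all these values in a Euclidean ball, using the helical solutions of [DDMR].
* Stern [St] constructed non-magnetic min-max solutions on every closed manifold, and asked whether their limit varifold is integral.
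* For the self-dual functional, in which $|F|^2$ carries a weight of order $\varepsilon^2$, limits of critical points with bounded energy are always integral [PS1].

### New results

**Theorem A.** *Let $(u_\varepsilon,A_\varepsilon)$ be critical points with $G_\varepsilon=O(L)$. Along a subsequence, (1.1) holds, $\nu_\varepsilon\rightharpoonup p\,\mathcal H^m\llcorner\Sigma$, and $J_*$ is carried by $\Sigma$ with multiplicity $N\in\{0,1,2,\dots\}$. At $\mathcal H^m$-a.e. point of $\Sigma$:*

1. *There is an integer $k\equiv N\pmod 2$ with $\frac12\sqrt\theta<p\le k\le\theta$.*
2. *We have $\theta\ge N$. If $N=1$, then $\theta\in\{1\}\cup[3,\infty)$. If $N=0$, then $\theta\in\{2\}\cup[4,\infty)$.*

*In particular $p\le\lfloor\theta\rfloor$ and $\theta\in\{1\}\cup[2,\infty)$ almost everywhere, and*
$$\int_\Sigma(\theta-\lfloor\theta\rfloor)\,d\mathcal H^m+\int_M f\ \le\ \lim_{\varepsilon\to0}\big(\mu_\varepsilon(M)-\nu_\varepsilon(M)\big).\tag{1.2}$$

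To state the integrality theorem, let
$$\mathcal X=\{(u,A)\in W^{1,2}\times W^{1,2}:\ |u|\le1,\ d^*A=0\}.$$
The group $\mathcal G$ of harmonic maps $M\to S^1$ acts on $\mathcal X$ by gauge transformations. In the non-magnetic case, $A=0$ and $\mathcal G=S^1$.

Let $\mathcal F$ be a family of nonempty compact subsets of $\mathcal X$, independent of $\varepsilon$. Call it *admissible* if it is preserved by every continuous $\mathcal G$-equivariant map $\mathcal X\to\mathcal X$ that fixes all configurations of zero energy. Since $\mathcal X$ is convex, such maps are homotopic to the identity through maps of the same kind. Thus admissibility is the usual deformation invariance. An example, on the trivial bundle with $D_0=d$, is Stern's class
$$\mathcal F_0=\{h(\overline{\mathbb D}_1):\ h\in C(\overline{\mathbb D}_1,\mathcal X),\ h(z)=(z,0)\text{ for }|z|=1\},$$
where $\mathbb D_1\subset\mathbb C$ is the unit disc.

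**Theorem B.** *Let $\mathcal F$ be admissible, and suppose that $c(L)=\inf_{\Gamma\in\mathcal F}\max_\Gamma G_\varepsilon$ is $O(L)$. There is a set $\mathcal S\subset(1,\infty)$ with*
$$\lim_{T\to\infty}\frac1{\log T}\int_{\mathcal S\cap(1,T)}\frac{dL}L=1,$$
*and, for each $L\in\mathcal S$, a critical point of $G_\varepsilon$ at level $c(L)$, with the following property. Every weak limit of $\mu_\varepsilon$, as $L\to\infty$ in $\mathcal S$, is the weight of a stationary **integral** varifold. In particular it has no diffuse part.*

*For $\mathcal F_0$ the hypothesis holds on every $M$, and these varifolds are nonzero.*

**Theorem C.** *Let $n\ge3$, let $N\ge1$ be an integer, and let $\theta\in[N,N^2]$. On the trivial bundle over the round sphere $S^n$ there is a sequence of critical points such that $\mu_\varepsilon\rightharpoonup\theta\,\mathcal H^m\llcorner S^{n-2}$ and $J_*$ has multiplicity $N$. If $\theta<N+2$, one can also arrange that $p=N$.*

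Taking $N=\lfloor\theta\rfloor$, every $\theta\in\{1\}\cup[2,\infty)$ occurs, with equality in $p\le\lfloor\theta\rfloor$. So the question of [CDO] has a negative answer in general, and a positive answer for suitably chosen min-max solutions. Theorem B makes no claim about every $\varepsilon$, or about every critical point at the min-max level.

The description of slices by vortex clusters, and the comparison of potential energy with degrees, come from [PS]. We obtain the slice description by a different, Fourier-analytic argument, and compare all clusters at almost every scale. A stopping-time argument then gives $p\le\lfloor\theta\rfloor$. Theorem B follows because Struwe's monotonicity trick [Str] makes the right side of (1.2) vanish. The examples are inspired by [DDMR, PS], but are obtained by equivariant minimization instead of gluing.

## 2. Global estimates

In Sections 2–4 we consider critical points with $G_\varepsilon=O(L)$ and $\varepsilon$ small. We usually omit the index $\varepsilon$. Put $\sigma=1-|u|^2$. Geodesic balls are denoted $\mathcal B_r(x)$, and $\Theta(x,r)=\mu_\varepsilon(\mathcal B_r(x))/(\omega_mr^m)$, where $\omega_m$ is the volume of the unit ball of $\mathbb R^m$.

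Besides (1.1), we use the following known facts. We give the references for the magnetic case; for the non-magnetic case see [BBO] and the appendix of [PS].

**(K1)** [CDO, Sections 1 and 5] Critical points are smooth in a suitable gauge. They satisfy $|u|\le1$, $d^*j=0$,
$$D^*Du=\varepsilon^{-2}\sigma u,\qquad \tfrac12\Delta\sigma=\varepsilon^{-2}\sigma(1-\sigma)-|Du|^2,$$
and, in the magnetic case, $d^*F=j$. The tensor $T=e\,g-\langle D_\cdot u,D_\cdot u\rangle-\langle\iota_\cdot F,\iota_\cdot F\rangle$ is divergence free.

**(K2)** [CDO, Lemma 1.8] $\int_M|F|^2=o(L)$.

**(K3)** Monotonicity [CDO, Remark 3.6]. There are $\alpha,r_0,C>0$ such that, for $r<R\le r_0$,
$$\Theta(x,r)+\frac1L\int_r^R\frac{\nu_\varepsilon(\mathcal B_s(x))}{\omega_ms^m}\,\frac{ds}s\le\Theta(x,R)+CR^\alpha .$$
In particular $\Theta$ is uniformly bounded.

**(K4)** Clearing-out [CDO, Proposition 4.6]. For each $b<1$ there is $\eta>0$ such that $|u(x)|\le b$ implies $L\,\Theta(x,r)\ge\eta\log(r/\varepsilon)$ for $C\varepsilon\le r\le r_0$. Hence $|u|\to1$ locally uniformly off $\Sigma$.

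The first lemma strictly improves the familiar bound $\varepsilon^2|Du|^2\le(1+o(1))\sigma$.

**Lemma 2.1.** *Let $\phi(s)=s-\frac1{2n}\big(\frac{s^2}2-\frac{s^3}3\big)$. Then $|F|\le C/\varepsilon$ and $\varepsilon^2|Du|^2\le(1+C\varepsilon)\phi(\sigma)$.*

*Proof.* The Bochner formula and (K1) give
$$\tfrac12\Delta|Du|^2\ge|D^2u|^2+\frac{|d\sigma|^2}{2\varepsilon^2}-\frac{\sigma+\beta}{\varepsilon^2}|Du|^2,\qquad \beta=C\varepsilon^2(1+\|F\|_\infty).$$
Also $|D^2u|^2\ge\frac1n|D^*Du|^2=\sigma^2(1-\sigma)/(n\varepsilon^4)$. For $0\le c<1$, put
$$\phi_c(s)=s-c\Big(\frac{s^2}2-\frac{s^3}3\Big),\qquad \xi=\varepsilon^2|Du|^2-\phi_c(\sigma)-\beta\sigma .$$
On $[0,1]$ we have $\phi_c''\le1$, $\phi_c'\le1$, and $\phi_c'(s)-s=(1-s)(1-cs)$. Therefore
$$\begin{aligned}\frac{\varepsilon^2}2\Delta\xi&\ge(1-\sigma)\Big[\frac{\sigma^2}n+(1-c\sigma)\varepsilon^2|Du|^2-(1+\beta)\sigma\Big]\\&\ge(1-\sigma)\Big[(1-c\sigma)\xi+\sigma^2\Big(\frac1n-c\big(\tfrac32+\beta\big)\Big)\Big].\end{aligned}$$
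Suppose $c(\frac32+\beta)\le\frac1n$. Testing with $\xi_+$ shows that $\xi_+$ is constant and $|u|^2\xi_+=0$. Since $\xi<0$ when $u\equiv0$, we get $\xi\le0$.

First take $c=0$. This gives $\|Du\|_\infty^2\le\varepsilon^{-2}+C(1+\|F\|_\infty)$. In the magnetic case, $F$ lies in a fixed cohomology class and $d^*F=j$, so elliptic estimates give $\|F\|_\infty\le C(1+\|Du\|_\infty)$. Hence $|F|\le C/\varepsilon$ and $\beta\le C\varepsilon$. Now take $c=\frac1{2n}$. ∎

The next lemma is a localized version, allowing a magnetic field, of the potential estimate in [BOS].

**Lemma 2.2.** *Fix a small $\tau>0$. Let $r=\varepsilon^{1-\tau}$, and let $U$ be the closed $r$-neighbourhood of $\{|u|\le\frac12\}$. There are $c,C>0$, depending on $\tau$, such that:*

* *(a) $\nu_\varepsilon(M\setminus U)\le C\varepsilon^c$;*
* *(b) $\Theta(x,s)\ge c$ for $x\in U$ and $2r\le s\le r_0$;*
* *(c) $\nu_\varepsilon(S\cap U)\le C\mu_\varepsilon(\{\operatorname{dist}(\cdot,S)<\varepsilon^{1-2\tau}\})$ for every Borel set $S$.*

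*Proof.* Part (b) follows from (K4). By (K3) and (b), each $x\in U$ has a radius $s\in(2r,\varepsilon^{1-2\tau})$ with
$$\nu_\varepsilon(\mathcal B_{5s}(x))\le Cs^m\le C\mu_\varepsilon(\mathcal B_s(x)).$$
Vitali's covering lemma gives (c).

For (a), let $x\notin U$ and work on $\mathcal B_r=\mathcal B_r(x)$. In the radial gauge, $D=d-iA$ with $|A|\le Cr\|F\|_\infty\le C\varepsilon^{-\tau}$. Write $u=\rho e^{i\varphi}$, where $\frac12\le\rho\le1$, and put $h=d\varphi-A$. Then
$$d^*(\rho^2h)=0,\qquad-\Delta(1-\rho)+\varepsilon^{-2}\rho(1+\rho)(1-\rho)=\rho|h|^2.\tag{2.1}$$
Test the second equation with $1-\rho$ times the square of a cutoff. This gives
$$\int_{\mathcal B_{r/4}}w\le C\varepsilon^{2\tau}\int_{\mathcal B_r}w+C\varepsilon^2\int_{\mathcal B_{r/2}}|h|^4 .$$
Meyers' estimate [Me] for the first equation gives an exponent $q\in(2,4)$, depending only on $M$, with
$$r^{-n}\int_{\mathcal B_{r/2}}|h|^q\le C\Big(r^{-n}\int_{\mathcal B_r}|h|^2\Big)^{q/2}+C\varepsilon^{-q\tau}.$$
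We have $|h|\le C/\varepsilon$ by Lemma 2.1, and $r^{-n}\int_{\mathcal B_r}|h|^2\le CL/r^2$ by (K3). Thus
$$\varepsilon^2\int_{\mathcal B_{r/2}}|h|^4\le C(\varepsilon^{2\tau}L)^{(q-2)/2}\int_{\mathcal B_r}e+C\varepsilon^{q-2-q\tau}r^n .$$
Take $\tau<(q-2)/q$, and sum over a maximal $r/4$-separated subset of $M\setminus U$. ∎

Thus $\nu_\varepsilon(M)\le C$. Any weak limit $\nu$ is supported in $\Sigma$ and satisfies $\nu\le C\mu$. So $\nu=p\,\mathcal H^m\llcorner\Sigma$ for some density $p$.

**A modified current.** We have $\int_0^1s^2/\phi(s)\,ds>\frac12$. We can therefore fix $a<2$, $b<1$, and a smooth nondecreasing function $H$ on $[0,1]$ such that
$$H=0\text{ near }0,\qquad H=1\text{ on }[b^2,1],\qquad H'(1-s)\,\phi(s)\le as^2 .$$
Put $\tilde j=H(|u|^2)|u|^{-2}j$. With $\rho$ and $h$ as above, $\tilde j=H(\rho^2)h$ and $|Du|^2=|d\rho|^2+\rho^2|h|^2$. Hence
$$d\tilde j=\Omega-HF,\qquad\Omega=2H'\,d\rho\wedge\rho h,\qquad|\Omega|\le H'|Du|^2\le(2a+o(1))\,w.\tag{2.2}$$
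The form $\Omega$ is supported in $\{|u|\le b\}$.

Lemma 2.1 gives $\sigma|Du|^2\le Cw$. Testing the equation for $\sigma$ with $\sigma$ gives $\int|d\sigma|^2\le C\int w$. Since $|d\rho|^2=\frac14|d\sigma|^2+\sigma|d\rho|^2$, we obtain, using (K2),
$$\|\tilde j-j\|_2\le C,\qquad\int_M\big|e-\tfrac12|\tilde j|^2\big|=o(L).\tag{2.3}$$
Moreover
$$\|\tilde j-j\|_1+\|(1-H)F\|_1\le C\int\sigma(|Du|+|F|)\le C\varepsilon L .$$
Hence $\Omega\rightharpoonup2\pi J_*$. In particular $|J_*|\le C\nu$, so $J_*$ is carried by $\Sigma$.

## 3. Blow-up and slicing

We write $B_r(y)$ for balls in $\mathbb R^m$, $\mathbb D_r(z)$ for discs in $\mathbb R^2$, and $\langle\cdot\rangle_B$ for the mean over $B$. Let $Q=[0,1)^m$.

Fix a point of $\Sigma$ at which $\mu$, $\nu$ and $J_*$ blow up to constant multiples of the tangent plane. Almost every point has this property. From now on, $\theta,p,N$ denote the values at that point. Fix a small $\delta>0$, and let $U$ be the set in Lemma 2.2 for $\tau=\delta/3$.

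Take normal coordinates $(y,z)\in\mathbb R^m\times\mathbb R^2$ in which the tangent plane is $P=\{z=0\}$. Dilate by $1/\lambda$, where $\lambda=\lambda_\varepsilon\ge1/L$ tends to zero. The new parameter $\varepsilon/\lambda$ satisfies $|\log(\varepsilon/\lambda)|=(1+o(1))L$.

In Sections 3 and 4, all symbols, including $\varepsilon$ and $L$, denote the rescaled objects. The curvature term in $e$ becomes $e_F=\frac12\lambda^{-2}|F|^2$. The metrics converge smoothly to the Euclidean metric, so we may use Euclidean norms and measures at the cost of factors $1+o(1)$.

If $\lambda\to0$ slowly enough, the following hold on every bounded set.

* The measures $\mu_\varepsilon$, $\nu_\varepsilon$ and $\frac1{2\pi}\Omega_{12}$ converge to $\theta$, $p$ and $N$ times $\mathcal H^m\llcorner P$. Here $\Omega_{12}$ is the $dz_1\wedge dz_2$ component, for a suitable orientation.
* We have $\int e_F=o(L)$. Lemma 2.1, (2.2), (2.3) and (K3) remain valid.
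* We have $\nu_\varepsilon(U^c)\to0$. Lemma 2.2(b) holds for $s\ge\varepsilon^{1-\delta}$, and Lemma 2.2(c) holds with radius $\varepsilon^{1-\delta}$.
* The sets $U$ and $\{|u|\le b\}$ lie in an $o(1)$-neighbourhood of $P$, by (K4).

Test $\operatorname{div}T=0$ with the vector field $(0,z)$ times a cutoff. We have $\int|z|e=o(L)$, and the trace of $T$ over the $z$-plane is at least $|D_yu|^2-Ce_F-o(1)e$. Thus, locally,
$$\int|D_yu|^2=o(L).\tag{3.1}$$
The $y$-components of $\operatorname{div}T=0$ now take the form
$$\nabla_ye=\operatorname{div}X+Y,\qquad\int(|X|+|Y|)=o(L),\tag{3.2}$$
because $|X|+|Y|\le C|D_yu||Du|+Ce_F+o(1)e$.

### Slice energies are almost constant

Define
$$E(y,z,r)=\frac1{\pi L}\int_{\mathbb D_r(z)}e(y,z')\,dz' .$$
Let $O_R(y,r)$ be the least number $O\ge0$ such that, for all $|z|\le1$,
$$\langle E(\cdot,z,r)\rangle_{B_{Rr}(y)}\le E(y,z,4r)+O,\qquad E(y,z,r)\le\langle E(\cdot,z,4r)\rangle_{B_{Rr}(y)}+O.\tag{3.3}$$

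**Lemma 3.1.** *For fixed $r>0$, $E(\cdot,0,r)\to\theta$ in $L^1_{\rm loc}$. For fixed $R\ge1$, $\ \sup_{0<r\le1}\int_QO_R(y,r)\,dy\to0$.*

*Proof.* We use Allard's strong constancy lemma [Al] in the following form. If $\psi\ge0$ and $\nabla\psi=\operatorname{div}X'+Y'$ on $B_{2\rho}$, with smooth data, then for every $\gamma>0$,
$$\int_{B_\rho}|\psi-\langle\psi\rangle_{B_\rho}|\le\int_{B_{2\rho}}\big(\gamma\psi+C_\gamma|X'|+C_\gamma\rho|Y'|\big).\tag{3.4}$$
We recall the reason. A sequence of counterexamples can be normalized so that $\rho=1$, $\int\psi_i=1$, and $X_i',Y_i'\to0$ in $L^1$. A subsequence of $\psi_i$ converges weakly to a constant. By the Calderón–Zygmund weak type inequality, on $B_{3/2}$ the function $\psi_i$ is harmonic up to a term that tends to zero both in measure and in distributions. So $\psi_i$ converges to the constant in measure on $B_1$. Since $\psi_i\ge0$ and the integrals converge, it converges in $L^1(B_1)$. This is a contradiction.

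Choose a smooth $\chi_0$ with $1_{\mathbb D_2}\le\chi_0\le1_{\mathbb D_3}$. For $c\in r\mathbb Z^2\cap\mathbb D_2$, set
$$\psi_c(y)=\frac1{\pi L}\int\chi_0\Big(\frac{z-c}r\Big)e(y,z)\,dz .$$
By (3.2), $\nabla\psi_c=\operatorname{div}X_c+Y_c$, where $\sum_c(|X_c|+r|Y_c|)\to0$ in $L^1_{\rm loc}$, uniformly in $r\le1$. Also $\sum_c\psi_c$ is bounded in $L^1_{\rm loc}$.

Cover $Q$ by balls of radius $Rr$ whose fourfold dilates have bounded overlap. Apply (3.4) with $\rho=2Rr$, and sum over the balls and over $c$. Letting first $\varepsilon\to0$ and then $\gamma\to0$, we obtain
$$\sum_c\int_Q\big\langle|\psi_c-\psi_c(y)|\big\rangle_{B_{Rr}(y)}\,dy\to0$$
uniformly in $r$. If $c$ is a grid point nearest to $z$, then $E(\cdot,z,r)\le\psi_c\le E(\cdot,z,4r)$. This proves the second claim. The first follows from (3.4) for $\psi_0$ with $r=1$, together with the weak convergence of $\mu_\varepsilon$. ∎

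### The current is almost divergence free on slices

Let $\chi$ be a cutoff equal to $1$ on $Q\times\mathbb D_{1/2}$ and supported in $(-1,2)^m\times\mathbb D_1$. Write $v=\chi\tilde j=(v_y,v_z)$.

**Lemma 3.2.** *$L^{-1/2}\|\operatorname{div}_zv_z(y,\cdot)\|_{H^{-1}(\mathbb R^2)}\to0$ in measure on $Q$.*

*Proof.* Since the energy concentrates on $P$, the form $L^{-1/2}\tilde j$ tends to zero in $L^1_{\rm loc}$ and weakly in $L^2_{\rm loc}$. Hence it tends to zero strongly in $H^{-1}_{\rm loc}$. Write $dv=\chi\Omega+\beta$. From $d^*j=0$, (2.2), (2.3) and (3.1), we get
$$\|v\|_1+\|v_y\|_2+\|\operatorname{div}v\|_{H^{-1}}+\|\beta\|_{H^{-1}}=o(\sqrt L),\qquad\|\chi\Omega\|_1+\varepsilon\|\chi\Omega\|_2\le C.\tag{3.5}$$
Let $\xi=(\eta,\zeta)$ be the variables dual to $(y,z)$. The mixed components of $dv$ give
$$\hat v_z=\frac{\zeta\,(\eta\cdot\hat v_y)}{|\eta|^2}+\sum_{s=1}^m\frac{\eta_s}{i|\eta|^2}\big(\widehat{\chi\Omega}+\hat\beta\big)_{y_sz}.\tag{3.6}$$

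Let $\psi\ge0$ be a Littlewood–Paley function, supported in $\frac12\le|\eta|\le2$, with $\sum_{l\in\mathbb Z}\psi(2^{-l}\eta)=1$ for $\eta\ne0$. Let $\varphi$ be smooth with $1_{\mathbb D_2}\le\varphi\le1_{\mathbb D_4}$. Fix $\gamma\in(0,\frac18)$, let $l_0=\lceil\log_2(1/\varepsilon)\rceil$, and define
$$\mathsf m_l=\psi(2^{-l}\eta)\,\varphi(2^{-l}\zeta/\gamma),\qquad\hat h_l=\mathsf m_l\sum_s\frac{\eta_s}{i|\eta|^2}(\widehat{\chi\Omega})_{y_sz}.$$
Put $\mathsf m=\sum_{l=0}^{l_0}\mathsf m_l$ and $h=\sum_{l=0}^{l_0}h_l$. We claim that
$$\|\operatorname{div}_z(v_z-h)\|_{L^2_yH^{-1}_z}=o(\sqrt L).\tag{3.7}$$
On the support of $\mathsf m$ we have $|\eta|\ge\frac12$ and $|\zeta|\le|\eta|$. So (3.5) and (3.6) give $\|\mathsf m\hat v_z-\hat h\|_2=o(\sqrt L)$.

It remains to bound $(1-\mathsf m)\,\zeta\cdot\hat v_z/(1+|\zeta|)$ in $L^2$. The set $\{\mathsf m\ne1\}$ is covered by three regions.

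* Where $|\xi|\le2$, use $|\hat v|\le\|v\|_1$.
* Where $|\zeta|\ge\gamma|\eta|$, use $|\zeta\cdot\hat v_z|\le|\widehat{\operatorname{div}v}|+|\eta||\hat v_y|$.
* Where $|\zeta|\le\gamma|\eta|$ and $|\eta|\ge1/\varepsilon$, use (3.6).

In each region, (3.5) gives the bound $o(\sqrt L)$. This proves (3.7).

Let $\mathcal M(y)$ be the Hardy–Littlewood maximal function of $y\mapsto\int|\chi\Omega|\,dz$. The function $h_l$ is the convolution of $\chi\Omega$ with a kernel
$$2^{-l}\cdot2^{lm}k_1(2^ly)\cdot(\gamma2^l)^2k_2(\gamma2^lz),$$
where $k_1,k_2$ are fixed Schwartz functions. Therefore
$$\|h_l(y,\cdot)\|_1\le C2^{-l}\mathcal M(y),\qquad\|h_l(y,\cdot)\|_\infty\le C\gamma^22^l\mathcal M(y).$$
It follows that
$$\|h(y,\cdot)\|_2^2\le2\sum_{l\le l'}\|h_l(y,\cdot)\|_\infty\|h_{l'}(y,\cdot)\|_1\le C\gamma^2\mathcal M(y)^2L .$$
Finally, $|\{\mathcal M>\gamma^{-1/2}\}|\le C\gamma^{1/2}$. Combine this with (3.7), and let $\gamma\to0$. ∎

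### Good slices

Put
$$W(y)=\frac1\pi\int_{\mathbb D_1}w\,dz,\qquad\Psi(y)=\frac1\pi\int_{\mathbb D_1}w\,1_U\,dz .$$
Both $\int_QW$ and $\int_Q\Psi$ tend to $p$. By the preceding results, the following countably many functions of $y$ tend to zero in measure on $Q$. All norms are taken in $z$.
$$\begin{gathered}E(y,0,1)-\theta,\qquad W-\Psi,\qquad L^{-1}\int_{\mathbb D_1}\big|e-\tfrac12|v_z|^2\big|\,dz,\\ L^{-1/2}\big(\|v_z\|_1+\|\operatorname{div}_zv_z\|_{H^{-1}}+\|\operatorname{curl}_zv_z-\chi\Omega_{12}\|_2\big),\\ \int_0^1O_R(y,\varepsilon^t/R')\,dt\qquad(R,R'=1,2,\dots).\end{gathered}\tag{3.8}$$
Call a sequence $y_\varepsilon\in Q$ *good* if $W(y_\varepsilon)$ is bounded and all the quantities in (3.8) tend to zero along it.

By Chebyshev's inequality and a diagonal argument, any sets $Z_\varepsilon\subset Q$ with $\liminf|Z_\varepsilon|>0$ contain a good sequence. If a further function tends to zero in measure on $Z_\varepsilon$, we can make it tend to zero along the sequence too.

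**Proposition 3.3.** *Let $y_\varepsilon$ be good. Along a subsequence there are finitely many points $z_i=z_i^\varepsilon\to0$ and fixed integers $\kappa_i$ with*
$$\sum\kappa_i=N,\qquad\sum|\kappa_i|\le a\liminf W(y_\varepsilon),\tag{3.9}$$
*such that*
$$\int_{\mathbb D_1}\big|e(y_\varepsilon,z)-\tfrac12|V|^2\big|\,dz=o(L),\quad\text{where }V=\sum\kappa_iV_i,\quad V_i=\frac{(z-z_i)^\perp}{\max(|z-z_i|,\varepsilon)^2}.\tag{3.10}$$

*Proof.* By Lemma 2.1, each point of the slice where $|u|\le b$ is the centre of a disc of radius $\varepsilon$ on which $\int w\,dz\ge c$. So, along a subsequence, these points are covered by a fixed number of disjoint discs $\mathbb D_{C\varepsilon}(z_i)$.

Let $\kappa_i$ be the degree of $u$ on the boundary of the $i$-th disc. Stokes' theorem gives
$$2\pi\kappa_i=\int_{\mathbb D_{C\varepsilon}(z_i)}\big(\Omega+(1-H)F\big)_{12}=\int_{\mathbb D_{C\varepsilon}(z_i)}\Omega_{12}+O(\varepsilon).$$
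With (2.2), this gives the inequality in (3.9), and we may take the $\kappa_i$ constant.

The degree on $\{y\}\times\partial\mathbb D_1$ does not depend on $y\in Q$. Apply Stokes' theorem on $\mathbb D_1$ and integrate over $Q$. This shows that the degree tends to $N$, so $\sum\kappa_i=N$.

The field $V$ is divergence free, and $\operatorname{curl}V=\sum2\kappa_i\varepsilon^{-2}1_{\mathbb D_\varepsilon(z_i)}$. The difference $\Omega_{12}-\operatorname{curl}V$ is supported in the small discs. On each of them it is $O(\varepsilon^{-2})$ and has integral $O(\varepsilon)$. By Poincaré's inequality it is bounded in $H^{-1}$.

Thus $v_z-\chi V$ is $o(\sqrt L)$ in $L^1$, and its divergence and curl are $o(\sqrt L)$ in $H^{-1}$. By Plancherel's theorem it is $o(\sqrt L)$ in $L^2$. This proves (3.10). ∎

We record the consequences for the energy. Suppose a disc has radius $r\ge2\varepsilon$, and the concentric disc of half the radius contains $z_i$ and $z_{i'}$. Integration over it gives
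$$\int V_i\cdot V_{i'}=2\pi\log\frac r{\max(|z_i-z_{i'}|,\varepsilon)}+O(1).\tag{3.11}$$
Pass to a subsequence along which all the limits
$$t_{ii'}=\lim\frac{\log\max(|z_i-z_{i'}|,\varepsilon)}{\log\varepsilon}\in[0,1]$$
exist. For $t\in(0,1)$ different from all $t_{ii'}$, the relation $t_{ii'}>t$ is an equivalence relation. Call its classes $I$ the *$t$-clusters*, and choose one point $z_I$ in each. Define
$$K(t)=\sum_I\Big(\sum_{i\in I}\kappa_i\Big)^2=\sum_{t_{ii'}>t}\kappa_i\kappa_{i'} .$$
Then $K(t)$ is an integer, and
$$K(t)\equiv N\pmod2,\qquad N\le K(t)\le\Big(\sum|\kappa_i|\Big)^2.\tag{3.12}$$
Fix $R>0$. On $\mathbb D_{R\varepsilon^t}(z_I)$, the fields $V_i$ with $i\notin I$ are bounded in $L^2$. So (3.10) and (3.11) give
$$\sum_IE(y_\varepsilon,z_I,R\varepsilon^t)\to\sum_{i,i'}\kappa_i\kappa_{i'}(t_{ii'}-t)_+=\int_t^1K .\tag{3.13}$$
The same computation on $\mathbb D_1$ gives
$$\theta=\int_0^1K.\tag{3.14}$$
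In the non-magnetic case, (3.14) is the energy identity of [PS].

## 4. Proof of Theorem A

Put $\overline\Psi(y,t)=\langle\Psi\rangle_{B_{\varepsilon^t}(y)}$. We first bound this local potential density by the integer $K(t)$.

**Lemma 4.1.** *Let $y_\varepsilon$ be good, with $K$ as above. Along a further subsequence,*
$$\liminf_{\varepsilon\to0}\overline\Psi(y_\varepsilon,t)\le K(t)\qquad\text{for a.e. }t\in(0,1-\delta).$$

*Proof.* Along a subsequence, $O_R(y_\varepsilon,\varepsilon^t/R')\to0$ for all $R,R'$ and all $t$ in a set $\mathcal T\subset(0,1-\delta)$ of full measure. Remove the numbers $t_{ii'}$ from $\mathcal T$. Put $x_I=(y_\varepsilon,z_I)$.

*Step 1: the potential lies near the clusters.* Let $t\in\mathcal T$, $\rho=\varepsilon^t$ and $r=\rho/R'$. Suppose that $x'=(y',z')$ lies in $U\cap(B_\rho(y_\varepsilon)\times\mathbb D_1)$. Then $\mathcal B_{r/2}(x')\subset B_{2\rho}(y_\varepsilon)\times\mathbb D_r(z')$. By Lemma 2.2(b) and (3.3) with $R=2R'$,
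$$E(y_\varepsilon,z',4r)\ge c(R')^{-m}-o(1).$$
If $z'$ were at distance at least $8r$ from every $z_i$, the left side would be $o(1)$ by (3.10). Since $R'$ is arbitrary, all such $z'$ lie within $o(\rho)$ of the points $z_I$. Hence, for fixed $\gamma>0$ and small $\varepsilon$,
$$U\cap\big(B_\rho(y_\varepsilon)\times\mathbb D_1\big)\subset\bigcup_I\mathcal B_{(1+\gamma)\rho}(x_I).\tag{4.1}$$

*Step 2: monotonicity.* Take $t_1<t_2$ in $\mathcal T$ with no $t_{ii'}$ between them, so that the clusters are the same throughout $[t_1,t_2]$. Put $r_1=\varepsilon^{t_1}$ and $r_2=\varepsilon^{t_2}$. Comparing balls with cylinders and using (3.3), we get
$$\Theta\Big(x_I,\frac{r_1}{1+\gamma}\Big)\le(1+\gamma)^mE(y_\varepsilon,z_I,4r_1)+o(1),$$
$$\Theta\big(x_I,(R+5)r_2\big)\ge\Big(\frac R{R+5}\Big)^mE(y_\varepsilon,z_I,r_2)-o(1).$$
Apply (K3) between these two radii, substitute $s=(1+\gamma)\varepsilon^t$, and sum over $I$. By (4.1), (3.13) and Fatou's lemma,
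$$(1+\gamma)^{-m}\int_{t_1}^{t_2}\liminf\overline\Psi(y_\varepsilon,t)\,dt\le(1+\gamma)^m\int_{t_1}^1K-\Big(\frac R{R+5}\Big)^m\int_{t_2}^1K .$$
Let $\gamma\to0$ and $R\to\infty$. The right side tends to $\int_{t_1}^{t_2}K$, and Lebesgue's differentiation theorem completes the proof. ∎

Unlike the slice energy, $\Psi$ is not known to converge strongly. The next lemma finds slices around which its mean is nevertheless almost as large as $p$ at most scales.

**Lemma 4.2.** *If $0\le\ell<p$, there are sets $Z_\varepsilon\subset Q$ with $\liminf|Z_\varepsilon|>0$ and*
$$\int_{Z_\varepsilon}\int_0^{1-\delta}\big(\ell-\overline\Psi(y,t)\big)_+\,dt\,dy\to0 .$$

*Proof.* Let $l_1$ be the largest integer with $2^{-l_1}\ge\varepsilon^{1-\delta}$. Let $Z^l$ be the union of those dyadic subcubes of $Q$ of side $2^{-l}$ for which the mean of $\Psi$ exceeds $\ell$ on the cube and on all its ancestors in $Q$. These sets decrease with $l$. Put $Z_\varepsilon=Z^{l_1}$.

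The $\varepsilon^{1-\delta}$-neighbourhood of $Z_\varepsilon\times\mathbb D_1$ lies in a set $Z'\times\mathbb D_2$ with $|Z'|\le C|Z_\varepsilon|$. So Lemma 2.2(c) and Lemma 3.1 give $\int_{Z_\varepsilon}\Psi\le C|Z_\varepsilon|+o(1)$. The complement $Q\setminus Z_\varepsilon$ is a disjoint union of cubes on which the mean of $\Psi$ is at most $\ell$. Therefore
$$p\le\ell+C|Z_\varepsilon|+o(1),$$
and so $\liminf|Z_\varepsilon|>0$.

Put $h=\lfloor\sqrt L\rfloor$. Let $h\le l\le l_1-h$ and $2^{-l-1}<\rho\le2^{-l}$. Summing over the cubes of $Z^{l+h}$ contained in $B_\rho(y)$ gives
$$\big(\ell-\langle\Psi\rangle_{B_\rho(y)}\big)_+\le\ell\,\frac{|B_\rho(y)\setminus Z^{l+h}|}{|B_\rho|}+C2^{-h}.$$
For $y\in Z_\varepsilon$ outside a set of measure $C2^{-h}$, the ball $B_\rho(y)$ lies in a single cube of generation $l-h$, and hence in $Z^{l-h}$. By Fubini's theorem,
$$\int_{Z_\varepsilon}\big(\ell-\langle\Psi\rangle_{B_\rho(y)}\big)_+\,dy\le\ell\,|Z^{l-h}\setminus Z^{l+h}|+C2^{-h}.$$
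By telescoping, $\sum_l|Z^{l-h}\setminus Z^{l+h}|\le2h$. Each $l$ corresponds to a $t$-interval of length $(\log2)/L$, and only $O(h)$ values of $l$ were omitted. So the double integral is $O(2^{-h}+h/L)$. ∎

**The lower bound for $p$.** For $\gamma>0$, the sets $\{y\in Q:W\le p+\gamma\}$ have measure bounded below. Choose a good sequence in them. By (3.9), (3.12) and (3.14),
$$N\le\theta,\qquad\sqrt\theta\le\sum|\kappa_i|\le a(p+\gamma).$$
Letting $\gamma\to0$ shows that $p>0$. Since $a<2$, a small choice of $\gamma$ then gives a good sequence with
$$\sqrt\theta\le\sum|\kappa_i|<2p.\tag{4.2}$$

**The upper bound for $p$.** Let $k$ be the least integer with $k\ge p$ and $k\equiv N\pmod2$. Choose $\ell$ with $\max(0,k-2)<\ell<p$. By Lemma 4.2, there is a good sequence along which $(\ell-\overline\Psi(y_\varepsilon,\cdot))_+\to0$ in $L^1(0,1-\delta)$. After passing to a subsequence, the convergence holds almost everywhere.

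Lemma 4.1 now gives $K\ge\ell$ a.e. on $(0,1-\delta)$. By (3.12), $K\ge k$ there. By (3.14), $\theta\ge(1-\delta)k$. Since $\delta$ is arbitrary, $\theta\ge k$. This proves part 1.

**The gaps.** Use the degrees in (4.2), and note that $\sum|\kappa_i|\equiv N\pmod2$.

* Suppose $N=1$ and $\theta>1$. Then $\sum|\kappa_i|\ge3$, so $p>\frac32$. Since $k$ is odd, $\theta\ge k\ge3$.
* Suppose $N=0$. Then $k$ is even and positive, so $\theta\ge2$. If $\sum|\kappa_i|=2$, the nonzero degrees are $+1$ and $-1$; then $K\le2$, and $\theta=2$ by (3.14). Otherwise $\sum|\kappa_i|\ge4$, so $p>2$ and $\theta\ge k\ge4$.

This proves part 2. Finally, (1.2) follows by integrating $p\le\lfloor\theta\rfloor$ over $\Sigma$. ∎

## 5. Proof of Theorem B

We use a discrete energy-decreasing map in place of a deformation lemma.

**Lemma 5.1.** *Fix $\varepsilon<1$ and write $G=G_\varepsilon$. There is a continuous $\mathcal G$-equivariant map $\mathcal R:\mathcal X\to\mathcal X$ such that:*

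* *(a) $G(\mathcal Rx)+\|\mathcal Rx-x\|_2^2\le G(x)$, and fixed points of $\mathcal R$ are critical points.*
* *(b) Suppose $G(x_i)$ is bounded and $G(x_i)-G(\mathcal Rx_i)\to0$. Then, modulo $\mathcal G$ and along a subsequence, $x_i$ converges in $L^2$ to a critical point $x$, and $G(x_i)\to G(x)$.*

*Proof.* Given $(u,A)$, let $u'$ minimize
$$v\mapsto G(v,A)+\varepsilon^{-2}\|v-u\|_2^2$$
among sections with $|v|\le1$. Then let $A'$ minimize
$$B\mapsto G(u',B)+\|B-A\|_2^2$$
among co-closed forms. Omit the second step in the non-magnetic case. Set $\mathcal R(u,A)=(u',A')$.

The Hessian of $\frac14(1-|v|^2)^2$ is at least $-1$. So the first problem is uniformly convex for the norm $\|D_Av\|_2+\|v\|_2$. The second is uniformly convex in $W^{1,2}$, by Gaffney's inequality. Thus the minimizers exist and are unique. Equivariance and the inequality in (a) follow.

The map $\mathcal R$ is continuous even from the $L^2$ topology to the $W^{1,2}$ topology. Indeed, let $(u_i,A_i)\to(u,A)\in\mathcal X$ in $L^2$. The curvature term is an additive constant in the first problem, and $\|D_{A_i}v-D_Av\|_2\le\|A_i-A\|_2$ when $|v|\le1$. So $u_i'$ is a minimizing sequence for the limit problem. Uniform convexity and dominated convergence give $u_i'\to u'$ in $W^{1,2}$, and hence in every $L^q$ with $q<\infty$. The functionals in the second problem then converge uniformly on bounded subsets of $W^{1,2}$. Hence $A_i'\to A'$ in $W^{1,2}$.

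Let $(u,A)$ be a fixed point. Projecting $v$ onto the unit disc does not increase the first functional, so $u$ minimizes it among all bounded sections. This gives the equation for $u$, and hence $d^*j=0$. In the magnetic case, $d^*F-j$ therefore annihilates exact forms. It annihilates co-closed forms by the second minimization, so it vanishes. This proves (a).

For (b), use $\mathcal G$ to make the harmonic parts of the $A_i$ bounded. Then $x_i$ is bounded in $W^{1,2}$, so a subsequence converges in $L^2$ to some $x\in\mathcal X$. We have $\mathcal Rx_i\to\mathcal Rx$ in $W^{1,2}$, and (a) forces $\mathcal Rx=x$. Finally, $\lim G(x_i)=\lim G(\mathcal Rx_i)=G(x)$. ∎

By (a), $\mathcal R$ fixes all configurations of zero energy, so it preserves $\mathcal F$.

Write $G^L$ for $G_\varepsilon$ with $\varepsilon=e^{-L}$. For $h>0$, with $w$ taken at the parameter $L$,
$$G^{L-h}\le G^L\le e^{2h}G^{L-h},\qquad G^L-G^{L-h}\le h\int w.\tag{5.1}$$
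In particular $c$ is locally Lipschitz.

**Lemma 5.2.** *If $c$ is differentiable at $L$, there is a critical point of $G^L$ at level $c(L)$ with $\int w\ge c'(L)$.*

*Proof.* Let $h_i\downarrow0$, and choose $\Gamma_i\in\mathcal F$ with $\max_{\Gamma_i}G^{L-h_i}\le c(L-h_i)+h_i^2$. Let $\mathcal R$ be the map associated with $G^L$. Since $\mathcal R\Gamma_i\in\mathcal F$, there is $x_i\in\Gamma_i$ with
$$c(L)\le G^L(\mathcal Rx_i)\le G^L(x_i)\le e^{2h_i}\big(c(L-h_i)+h_i^2\big)\to c(L).$$
By (5.1),
$$h_i\int w(x_i)\ge c(L)-c(L-h_i)-h_i^2 .$$
Now apply Lemma 5.1(b). The quantity $\int w$ passes to the limit, because the sections are uniformly bounded and converge in $L^2$. ∎

**Integrality.** Choose such a critical point at every point of differentiability, and put $\Xi(L)=c(L)/L-c'(L)$. Then
$$\Xi(L)\ge\pi\big(\mu_\varepsilon(M)-\nu_\varepsilon(M)\big).\tag{5.2}$$
Applying (1.2) to arbitrary sequences of these critical points gives $\liminf_{L\to\infty}\Xi(L)\ge0$. On the other hand, $(c/L)'=-\Xi/L$, so
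$$\int_1^T\Xi(L)\,\frac{dL}L=c(1)-\frac{c(T)}T\le c(1).$$
Together these imply
$$\frac1{\log T}\int_1^T|\Xi(L)|\,\frac{dL}L\to0 .$$
By the Koopman–von Neumann lemma in the variable $\log L$, we have $\Xi\to0$ along a set $\mathcal S$ of logarithmic density one. Along any sequence tending to infinity in $\mathcal S$, (5.2) and (1.2) give $f=0$ and $\theta=\lfloor\theta\rfloor$ almost everywhere.

**The class $\mathcal F_0$.** For the non-magnetic functional, Stern [St] proved that $C^{-1}L\le c(L)\le CL$ for large $L$. This completes that case. Taking $A=0$ gives the same upper bound in the magnetic case. It remains to show that the magnetic limits are nonzero. We adapt the arguments of [St, PS1].

First, $c(L)>0$. Otherwise, by Lemma 5.1(b), there are maps $h$ as in the definition of $\mathcal F_0$ whose images lie arbitrarily $L^2$-close to the zero-energy set $\mathcal G\cdot(1,0)$. The connection forms in this set form a discrete lattice. By connectedness, the image of $h$ lies close to the circle $\{(z,0):|z|=1\}$. The mean value of the section then defines a map $\overline{\mathbb D}_1\to\mathbb C\setminus\{0\}$ that is the identity on the boundary. This is impossible.

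Now suppose that a limit $\mu$ vanishes. By (K4), $|u|\ge\frac12$ on $M$ for small $\varepsilon$. Then $d(j/|u|^2)=-F$, so
$$\int|F|^2=-\int\big\langle d^*F,\,j/|u|^2\big\rangle=-\int|j|^2/|u|^2 .$$
Hence $F=0$ and $j=0$. Integrating the second equation in (2.1) gives $|u|=1$. So $c(L)=0$, a contradiction. ∎

**Remark.** Along a $C^1$ branch of critical points parametrized by $L\in[L_0,\infty)$, the energy $c(L)$ satisfies $c'(L)=\int w$. So the conclusion of Theorem B also holds for every such branch with energy $O(L)$.

## 6. Proof of Theorem C

Write points of $S^n$ as $(z,\sqrt{1-|z|^2}\,y)$. Here $z=|z|e^{i\vartheta}\in\overline{\mathbb D}_1$, and $y=(y_1,y')$ lies in $\Sigma=S^{n-2}\subset\mathbb C\times\mathbb R^{n-3}$. On $\{|z|\le\frac12\}$, the metric is the product metric up to a relative error $O(|z|^2)$.

Let $k$ be an integer with
$$L^2\le k\le\varepsilon^{-1}L^{-2}.\tag{6.1}$$
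Consider the isometric circle action $\Phi_\alpha(z,y_1,y')=(e^{ik\alpha}z,e^{i\alpha}y_1,y')$, and let
$$\mathcal X_k=\{(u,A)\in\mathcal X:\ u\circ\Phi_\alpha=e^{ikN\alpha}u,\ \ \Phi_\alpha^*A=A\ \text{ for all }\alpha\}.$$
By the direct method, $G_\varepsilon$ attains its minimum $c_k(L)$ on $\mathcal X_k$. The map $\mathcal R$ preserves $\mathcal X_k$, by uniqueness in its two defining problems. So a minimizer is a fixed point of $\mathcal R$, and hence a critical point.

We show that, along any sequence with $L\to\infty$ satisfying (6.1),
$$c_k(L)=\pi|\Sigma|\big(NL+(N^2-N)\log k\big)+o(L).\tag{6.2}$$

**Upper bound.** Let $\chi$ be a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. Put $\Pi(z)=z/\max(1,|z|)$, and define
$$q=\frac{\chi(|z|)}{kL}\,|y_1|\Big(\frac{y_1}{|y_1|}\Big)^k,\qquad u=\prod_{l=1}^N\Pi\Big(\frac{z-e^{2\pi il/N}q}\varepsilon\Big),\qquad A=0 .$$
The function $q$ is $C/L$-Lipschitz, and $q\circ\Phi_\alpha=e^{ik\alpha}q$. So $(u,0)\in\mathcal X_k$.

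The region $\{|z|\ge\frac12\}$, the potential term, the $y$-derivatives and the metric error together contribute $O(1)$ to the energy. By (3.11), the remaining energy in the slice over $y$ is at most
$$\pi NL+\pi N(N-1)\log\frac{kL}{|y_1|}+C .$$
Since $\log|y_1|$ is integrable on $\Sigma$, the upper bound in (6.2) follows.

**Lower bound.** Let $(u,A)$ be a minimizer. By the upper bound, Section 2 applies to it. Since $d^*A=0$ and $H^1(S^n)=0$, (K2) gives $\|A\|_2=o(\sqrt L)$. We may therefore replace $e$ by $\frac12|du|^2+\frac12w$, with an error $o(L)$ in $L^1$.

Let $\mathsf Y$ be the generator of rotations of $y_1$. It is orthogonal to $\partial_\vartheta$, and $|\mathsf Y|\le1$. Equivariance says that $k\partial_\vartheta u+\mathsf Yu=ikNu$. With $\tilde u=e^{-iN\vartheta}u$, this implies
$$|du|^2\ge\frac{N^2|u|^2}{|z|^2+k^{-2}},\qquad|\partial_\vartheta\tilde u|\le\frac{|du|}k.\tag{6.3}$$
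Put $\rho=L/k$, so that $\varepsilon L^3\le\rho\le1/L$. We have $\int_{\{|z|>\rho\}}\sigma|z|^{-2}\le C\|\sigma\|_2/\rho\to0$. So for every fixed $r_1\in(0,\frac12)$, the first inequality in (6.3) gives
$$\int_{\{2\rho<|z|<r_1\}}e\ge\pi N^2|\Sigma|\log k-o(L).\tag{6.4}$$

Next use the second inequality in (6.3), together with the bound $\int w\le C$ from Lemma 2.2. They provide a radius $r\in(\rho,2\rho)$ with
$$\int_\Sigma\int_0^{2\pi}\Big(L|\partial_\vartheta\tilde u|^2+\frac{r^2}{\varepsilon^2}\sigma^2\Big)(re^{i\vartheta},y)\,d\vartheta\,dy\le C .$$
For $y$ outside a set of measure $O(L^{-1/2})$, the inner integral is at most $\sqrt L$. For these $y$, the function $\tilde u$ is uniformly close to a unimodular constant on the circle $|z|=r$.

Across the annulus $r<|z|<2r$, interpolate the modulus of $\tilde u$ linearly to $1$, and its phase linearly to its mean. This extends $u(\cdot,y)|_{\mathbb D_r}$ to $\mathbb D_{2r}$ at an energy cost $O(\sqrt L)$. The new boundary value is a unimodular constant times $e^{iN\vartheta}$.

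By the lower bound of Bethuel–Brezis–Hélein [BBH], every map on $\mathbb D_{2r}$ with this boundary value has energy at least $\pi N\log(2r/\varepsilon)-C$. Integrating in $y$, we get
$$\int_{\{|z|<2\rho\}}e\ge\pi N|\Sigma|(L-\log k)-o(L).\tag{6.5}$$
Adding (6.4) and (6.5) proves (6.2).

**The limit.** Write $\theta=N+(N^2-N)s$ with $s\in[0,1]$. Choose $k\ge4L^2$ satisfying (6.1), with $(\log k)/L\to s$.

Since $r_1$ was arbitrary, (6.2), (6.4) and (6.5) show that every limit $\mu$ is supported on $\Sigma$ and has mass $\theta|\Sigma|$. By the constancy theorem for stationary varifolds, $\mu=\theta\,\mathcal H^m\llcorner\Sigma$.

Away from $\Sigma$ we have $|u|\to1$ locally uniformly, and $\partial_\vartheta\tilde u\to0$ in $L^2$ by (6.3). So $u$ has degree $N$ around $\Sigma$. By Stokes' theorem, as in Proposition 3.3, the cycle $J_*$ has multiplicity $N$.

**The potential density.** Suppose $\theta<N+2$. With $k$ as chosen, (6.1) remains valid when $L$ is replaced by any $L'\in[L,2L]$. By (6.2), we can choose $\gamma\to0$ so slowly that
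$$c_k((1+\gamma)L)-c_k(L)=\big(\pi N|\Sigma|+o(1)\big)\gamma L .$$
Since $c_k$ is locally Lipschitz, there is a point of differentiability $L'\in(L,(1+\gamma)L)$ with $c_k'(L')\ge\pi N|\Sigma|-o(1)$.

Let $x$ be a minimizer at the parameter $L'$. The function $t\mapsto G^t(x)-c_k(t)$ is nonnegative and vanishes at $L'$. Hence $\int w(x)=c_k'(L')$. These minimizers have the same limit $\mu$ and the same multiplicity, and they satisfy $\int_\Sigma p\ge N|\Sigma|$. Theorem A gives $p\le N$ almost everywhere. Therefore $p=N$. ∎
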